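\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

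\title{Solvable Fundamental Groups and the Absolute Anabelian Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Grothendieck predicted that a hyperbolic curve over an arithmetic field can be read off from its \'etale fundamental group, viewed as an extension of the Galois group of the field. S.~Mochizuki proved this over sub-$p$-adic fields \cite{LocProP}. The Galois group of a $p$-adic field does not determine the field, so the following absolute form is a much stronger assertion.

\begin{conj}\label{AAC}
Every isomorphism between the \'etale fundamental groups of two hyperbolic curves over finite extensions of $\Q_p$ comes, up to conjugation, from a unique isomorphism of schemes.
\end{conj}

It was proved by Mochizuki for curves of quasi-Belyi type \cite{AAG2}, by E.~Lepage for curves satisfying resolution of non-singularities \cite{Lep}, and by Mochizuki and S.~Tsujimura for all hyperbolic curves \cite{MT}. The last paper also treats geometrically pro-$\Sigma$ groups, where $\Sigma$ contains $p$ and another prime. These proofs use covers of unbounded derived length. Results for bounded derived length are known relative to a fixed Galois group: see \cite[Thm 18.1]{LocProP}, which uses the five-step solvable pro-$p$ quotient, and N.~Yamaguchi's metabelian and three-step theorems over finitely generated fields \cite{Yam}.

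This paper determines the derived length needed in the absolute setting. Let $\Pi_X$ and $\Delta_X$ be the arithmetic and geometric fundamental groups of $X$, and $\Delta_X^{[m]}$ the closed derived series of $\Delta_X$. Put $\Delta^m_X=\Delta_X/\Delta_X^{[m]}$ and $\Pi^m_X=\Pi_X/\Delta_X^{[m]}$.

\begin{thm}\label{main}
Let $K,L$ be finite extensions of $\Q_p$, let $X/K$ and $Y/L$ be hyperbolic curves, and let $m\geq3$. Let $\alpha:\Pi^m_X\to\Pi^m_Y$ be any continuous homomorphism with open image. Then $\alpha(\Delta_X^m)\subset\Delta_Y^m$, and there is a unique dominant morphism of schemes $f:X\to Y$ such that $f$ and $\alpha$ induce the same homomorphism $\Pi^{m-2}_X\to\Pi^{m-2}_Y$ up to conjugation. If $\alpha$ is an isomorphism, so is $f$.
\end{thm}

Thus the abstract profinite group $\Pi^3_X$ determines both $K$ and $X$. The number $3$ is optimal:

\begin{thm}\label{sharp}
For every odd $p$ there are non-isomorphic finite extensions $K,L$ of $\Q_p$ such that the groups $\Pi^2$ of $\mathbb P^1_K\setminus\{0,1,\infty\}$ and $\mathbb P^1_L\setminus\{0,1,\infty\}$ are isomorphic.
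\end{thm}

Isomorphisms of full fundamental groups preserve the geometric subgroups \cite[Lem. 1.1.4]{HypCurve}, so letting $m$ grow gives a new proof of Conjecture \ref{AAC}. It uses neither resolution of non-singularities nor the relative theorem. We do not decide whether $m-2$ can be replaced by $m-1$, and we do not treat pro-$\Sigma$ variants.

Each of the three solvable steps has a role. The first gives abelian covers $Y'$ of $Y$. The second gives $\Z_p(1)$-torsors $c$ on $Y'$, and each has a Hodge--Tate form $\omega_c$. The third gives the mod $\ell$ cohomology of these torsors. By a stationary phase argument, this cohomology localizes at the zeros of $\omega_c$, so $\alpha$ matches zeros on the two sides. Differentiating with respect to $c$ produces a quadratic expression, from which we recover the multiplication of the base field and then the canonical embedding of the curve. The main difficulty is to find enough zeros on covers that are merely abelian. For curves with good reduction, this rests on an estimate for jets of logarithmic forms in characteristic $p$.

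The use of zeros of Hodge--Tate forms, and their construction by counting dimensions in toric and ordinary parts of Jacobians, come from \cite{RNSMumf,Lep,MT}. Ordinary parts are supplied by Raynaud's theta divisor \cite{Ray}. For Fermat curves, our stationary phase formula is related to the computation of Jacobi sum characters in \cite{CM}.

\section{Hodge--Tate forms}

Fix $\overline\Q_p$ with completion $C$. For $M/\Q_p$ finite, let $G_M\supset I_M\supset P_M$ be the Galois, inertia and wild inertia groups, and let $\breve M=C^{I_M}$. Let $C_0$ be the algebraic closure of $\breve\Q_p$ in $C$. The letter $F$ denotes a finite extension of $\breve\Q_p$. By \cite{Tate}, a character $\eta:G_F\to\Z_p^\times$ with $C(\eta)^{G_F}\neq0$ has finite image.

Let $\mathbb U=\varprojlim_{x\mapsto x^p}(1+\mathfrak m_C)$, which embeds in $B_{\mathrm{cris}}^{\varphi=p}$ \cite{Fon}. The logarithm gives an exact sequence
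\begin{equation}\label{fund}
0\to\Q_p(1)\to\mathbb U\to C\to0 .
\end{equation}
For a closed subgroup $\Gamma\subset G_F$, let $\kappa:C^\Gamma\to H^1(\Gamma,\Q_p(1))$ be the boundary map. It is continuous, and $\kappa(\log u)$ is the Kummer class of the principal unit $u$. The logarithm normalized by $\log p=0$ defines a bounded map $\log:H^1(G_F,\Q_p(1))\to F$. It is Galois equivariant, its kernel is a line, and $\log\circ\kappa=\mathrm{id}$.

For a smooth connected curve $Z=\overline Z\setminus S$ of genus $g$, put $H(Z)=H^1(Z_C,\Q_p(1))$ and $\Omega(Z)=H^0(\overline Z_C,\Omega^1(\log S))$. Zeros of elements of $\Omega(Z)$ are always taken as zeros of sections of $\Omega^1(\log S)$.

\begin{prop}\label{HT}
There is a linear map $c\mapsto\omega_c$ from $H(Z)$ to $\Omega(Z)$, compatible with pullbacks, Galois actions and residues, with the following properties.
\begin{enumerate}
\item Let $c$ be integral, and let $D\to Z^{\mathrm{an}}$ be a map from an open disk over a complete algebraically closed extension of $C$. Then $c|_D$ is the Kummer class of a unique unit $u$ with $u(0)=1$, and $du/u=\omega_c|_D$.
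\item The map $H(Z)\otimes C\to\Omega(Z)$ is onto. If $Z$ is defined over $F$, its kernel is isomorphic to $C(1)^g$.
\end{enumerate}
\end{prop}
\begin{proof}
We use the Hodge--Tate map of \cite[Lem. 3.24]{Sch}, as in \cite[\S1]{Lep}. It sends the Kummer class of $u$ to $du/u$. On a closed subdisk of $D$, the class $c$ modulo $p^n$ is given by a unit $u_n$, with $u_{n+1}=u_nv_n^{p^n}$ and $u_n(0)=v_n(0)=1$. On any smaller disk, $|v_n-1|$ is uniformly bounded away from $1$, so $u_n$ converges. The limits are determined by $\omega_c$, hence glue. This proves (1).

Near a cusp, $c$ is an unramified class plus a multiple of the Kummer class of a parameter. So $\omega_c$ has at most a simple pole there, with the expected residue, and is algebraic by GAGA. For $S=\emptyset$, (2) is the Hodge--Tate decomposition. The general case follows by taking residues.
\end{proof}

\begin{dfn}
Let $Z$ be defined over $F$. A subrepresentation $V\subset H(Z)$ is \emph{ordinary} over $F$ if it has a subrepresentation $V^0$ such that $G_F$ acts trivially on $V^0(-1)$ and on $V/V^0$.
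\end{dfn}

\begin{prop}\label{ord}
If $V$ is ordinary over $F$ and $c\in V$, then $\omega_c$ is defined over $F$, and it vanishes if and only if $c\in V^0$.
\end{prop}
\begin{proof}
As $C(-1)^{G_F}=0$, the map $\omega$ kills $V^0$. Its image is therefore fixed by $G_F$. If $V^1$ is its kernel on $V$, then $V^1\otimes C$ embeds in $C(1)^g$, so the trivial representation $V^1/V^0$ is zero.
\end{proof}

\begin{dfn}
A \emph{simple zero} of an ordinary space $V$ is a pair $(c,z)$, where $c\in V$ and $z\in Z(C_0)$ is a simple zero of $\omega_c$. Given a parameter $t$ at $z$ defined over $C_0$, write $\omega_h=f_h(t)\,dt$ and put
\[W_z=\{f_h(0):h\in V\},\qquad a_z=f_c'(0).\]
\end{dfn}

The point $z$ moves analytically with $c$, over a fixed field $F$. Its derivative in the direction $c'\in V$ is $-f_{c'}(0)/a_z$.

\begin{prop}\label{inv}
Let $V_1,V_2$ be $p$-adic representations of a profinite group $G$, whose image in $GL(V_1\oplus V_2)$ has connected Zariski closure. Let $G'$ be open and normal in $G$, and let $\Gamma$ be the kernel of its action on $V_1\oplus V_2$. Then every class $\xi\in H^1(G',V_1)$ that vanishes on $\Gamma$ is fixed by $G$.
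\end{prop}
\begin{proof}
The class $\xi$ comes from $H^1(G'/\Gamma,V_1)$. This group embeds in $H^1(\mathfrak g,V_1)$, where $\mathfrak g$ is the Lie algebra of $G'/\Gamma$ \cite[Ch. V]{Laz}. The Zariski closure acts algebraically on $H^1(\mathfrak g,V_1)$, and its dense subgroup $G'/\Gamma$ fixes $\xi$.
\end{proof}

The connectedness hypothesis holds for open subgroups of inertia acting on $\Q_p(1)$. It is preserved when an ordinary space is added to a representation containing $\Q_p(1)$, since the Zariski closure is then extended by a unipotent group.

\section{Jets of logarithmic forms}

Let $k=\overline\F_p$, and let $\cC$ be a smooth proper curve of genus $g\geq2$ over $k$, with theta divisor $\Theta$. We use three facts from \cite[\S\S1.8, 4.1, 4.3]{Ray}.
\begin{enumerate}
\item[(R1)] Let $\cE$ be a vector bundle of rank $R$ such that $\cE\otimes\cM$ has no cohomology for some $\cM\in\Pic^0\cC$. Then the $\cM$ for which this fails lie on an effective divisor algebraically equivalent to $R\Theta$.
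\item[(R2)] For $\cM$ outside a divisor, Frobenius $H^1(\cM)\to H^1(\cM^p)$ is bijective.
\item[(R3)] If $p\nmid N$, an effective divisor algebraically equivalent to $R\Theta$ contains at most $3^{g-1}g!\,RN^{2g-2}$ points of any coset of the $N$-torsion.
\end{enumerate}
For (R3), one intersects the divisor with $g-1$ general members of $|[N]^*3\Theta|$ passing through the coset.

A character $\chi$ of $\pi_1(\cC)$ of order prime to $p$ defines a line bundle $\cL_\chi$. Call $\chi$ \emph{good} if $\chi\ne1$ and Frobenius is bijective on $H^1(\cL_\chi^{\pm p^j})$ for all $j\geq0$. By (R2) and (R3), all but a proportion $O(1/N)$ of the characters killed by $N$ are good. This also holds in genus one, where every nontrivial character is good.

Now let $\cC$ be defined over $\F_q$, with a rational point. Let $\cC_N\to\cC$ be the pullback of multiplication by $N$ on the Jacobian, and $T_N$ its geometric Galois group. For a set $\cS$ of good characters of $T_N$ stable under $\chi\mapsto\chi^p$, put
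\[\Omega_\cS=\bigoplus_{\chi\in\cS}H^0(\cC,\Omega^1\otimes\cL_\chi)\subset H^0(\cC_N,\Omega^1).\]
The Cartier operator is bijective on $\Omega_\cS$. Its fixed vectors, the logarithmic forms, form an $\F_p$-space $U_\cS$ with $U_\cS\otimes k=\Omega_\cS$.

Fix a nonempty open $\cC^\circ\subset\cC$ and an \'etale map $t:\cC^\circ\to\mathbb A^1$, both defined over $\F_q$. Let $\cC_N^\circ$ be the preimage of $\cC^\circ$. For a form $u=f\,dt$, let $\partial_\nu u$ be the $\nu$-th Hasse derivative of $f$ with respect to $t$. In this section $n$ tends to infinity, and
\[R=p^n,\qquad e=8gn,\qquad N=p^e-1 .\]

\begin{prop}\label{order}
There is $\gamma>0$ such that, for large $n$, one can choose $\cS$ with $|\cS|\geq\gamma N^{2g}$ and an integer $a\leq N^{2g-1+o(1)}$ such that the Frobenius of $\F_{q^a}$ acts trivially on $T_N$ and on $U_\cS$.
\end{prop}
\begin{proof}
For all but finitely many primes $\ell$, Frobenius is semisimple on the $\ell$-torsion of the Jacobian. For $\ell\mid N$ its $e$-th power is symplectic, and a semisimple element of $Sp_{2g}(\F_\ell)$ has order at most $(\ell+1)^g$. So the order $a_0$ of Frobenius on $T_N$ is at most a constant times
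\[e\prod_{\ell^j\parallel N}(\ell+1)^g\ell^{j-1}\leq N^{g+o(1)}.\]
The $a_0$-th power of Frobenius commutes with $T_N$. After tensoring the logarithmic forms with $\F_{p^e}$, it acts linearly on each good $\chi$-part, which has dimension $g-1$. The degrees of the irreducible factors of its characteristic polynomial form a partition $(j_i)$ of $g-1$, which is the same for $\chi$ and $\chi^p$. Let $\cS$ consist of the good characters with the most frequent partition, and take $a=a_0p^g\prod_i(p^{ej_i}-1)$.
\end{proof}

Fix such $\cS$ and $a$.

\begin{prop}\label{classical}
Let $n$ be large, and let $\Omega'\subset\Omega_\cS$ have codimension at most $N^{2g-1/3}$. Then the jet map $(\partial_\nu)_{\nu<R}:\Omega'\to k^R$ is onto at some point of $\cC_N^\circ(k)$.
\end{prop}
\begin{proof}
Fix $\tilde z\in\cC_N^\circ(k)$ above $z$, and put $N'=R-1$, a divisor of $N$. By the residue pairing, a nonzero linear form on jets at $\tilde z$ is a polar part $\xi$ at $z$, of some order $d\leq R$. We claim that in each coset of the group of characters killed by $N'$, only $O(RN'^{2g-2})$ characters $\chi$ have $H^0(\Omega^1\otimes\cL_\chi)$ annihilated by $\xi$.

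Let $\Fr:\cC\to\cC^{(R)}$ be the relative Frobenius of degree $R$. For $\cM\in\Pic^0\cC^{(R)}$, the bundle $\Fr^*\cM$ has a trivialization modulo $\mathfrak m_z^R$, canonical up to a scalar. When $\cM$ is $N$-torsion, this is the trivialization given by $\tilde z$, because the $R$-th power of a unit is constant modulo $\mathfrak m_z^R$. Put $\cE=\Fr_*(\cO+k\xi)$, a vector bundle of rank $R$. If $\xi$ annihilates $H^0(\Omega^1\otimes\Fr^*\cM)$, then $H^0(\cE\otimes\cM^{-1})\neq0$ by Serre duality.

Suppose that $H^0(\cE\otimes\cM^{-1})\ne0$ for all $\cM$. Outside the finite set where $\Fr^*\cM$ is trivial, this space is a line. It is spanned by a section of $\Fr^*\cM^{-1}(dz)$ that does not vanish at $z$. The divisor of this section defines a morphism from the complement of a finite set in $\Pic^0\cC^{(R)}$ to the affine variety $\mathrm{Sym}^d(\cC\setminus z)$. As $g\geq2$, this morphism is constant. That is absurd, since the divisor determines $\Fr^*\cM$.

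So $H^0(\cE\otimes\cM_0^{-1})=0$ for some $\cM_0$. As long as $H^1(\cE\otimes\cM_0^{-1})\ne0$, a suitable enlargement of $\cE$ of colength one lowers its dimension without creating sections. Applying (R1) and (R3) to the final bundle proves the claim.

At least a proportion $\gamma/2$ of the cosets meet $\cS$ with density at least $\gamma/2$. Since $R/N'^2\to0$, the claim shows that the part of $\Omega_\cS$ belonging to such a coset maps onto the jets at $\tilde z$. The cosets are indexed by the characters of $T'=N'T_N$. Let $\mathcal T$ be the set of characters of $T'$ indexing these dense cosets. Choose $P\subset T'$ such that the matrix $(\theta(\sigma))_{\theta\in\mathcal T,\sigma\in P}$ is invertible. The jet at $\sigma\tilde z$ of a form in the $\theta$-part is $\theta(\sigma)$ times its jet at $\tilde z$. So $\Omega_\cS$ maps onto the direct sum of the jet spaces at the points $\sigma\tilde z$, $\sigma\in P$. For large $n$,
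\[|P|\geq\tfrac\gamma2(N/N')^{2g}>N^{2g-1/3}.\]
Hence the image of $\Omega'$ cannot lie in a product of hyperplanes of these jet spaces, and it maps onto one of them.
\end{proof}

\begin{prop}\label{jets}
Put $Q=q^{aR}=p^s$. There is $\gamma'>0$ such that, for every $r$ and all sufficiently large $n$, there is $z\in\cC_N^\circ(\F_Q)$ at which the map $(\partial_0,\dots,\partial_r):U_\cS\to\F_Q^{r+1}$ has $\F_p$-rank at least $\gamma'rs$.
\end{prop}
\begin{proof}
For large $n$ we have $R\leq s\leq N^{2g-1/2}$. Put $w=\lfloor n/2\rfloor$, $l=(2g+2)e$, $B=\lfloor s/l\rfloor$, and
\[\cN=\{p^j(i+1)-1:\ 0\leq j<w,\ 0\leq i\leq r,\ p\nmid i+1\}.\]
The elements of $\cN$ are less than $R$. Moreover $\gamma'rs\leq B|\cN|\leq N^{2g-1/3}$, for a constant $\gamma'>0$ depending only on $g$. On logarithmic forms, $\partial_{p^j(i+1)-1}=\partial_i^{p^j}$. So the maps
\[u\mapsto(\partial_\nu u(z))^{p^{bl}}\qquad(\nu\in\cN,\ 0\leq b<B)\]
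factor through the $r$-jet at $z$. It suffices to find $z\in\cC_N^\circ(\F_Q)$ for which they are linearly independent in $\Hom_{\F_p}(U_\cS,k)=\Omega_\cS^*$.

First allow a different point $z_b\in\cC_N^\circ(k)$ for each $b$. Raising values to the power $p^{bl}$ is a semilinear bijection of $\Omega_\cS^*$. So Proposition \ref{classical} lets us choose $z_0,z_1,\dots$ successively so that the resulting maps are independent. Choose forms $u_i\in U_\cS$ on which their determinant is nonzero, and consider the rational function on $\cC_N$
\[\Phi=\det\big((\partial_\nu u_i)^{p^{bl}}\big)_{(\nu,b),i}.\]

The function $\partial_\nu u$ has poles only above $\cC\setminus\cC^\circ$, of order $O(\nu+1)$. This follows from the implicit function theorem in the completed local fields at these points, and the constant does not depend on $N$ because $\cC_N\to\cC$ is \'etale. So the minors of size $|\cN|$ of $(\partial_\nu u_i)_{\nu\in\cN,i}$ lie in $H^0(\cO(\mathfrak D))$, for a divisor $\mathfrak D$ above $\cC\setminus\cC^\circ$ of degree at most $N^{2g+1}<p^l$.

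Choose a basis $(\phi_j)$ of $H^0(\cO(\mathfrak D))$ whose members vanish to distinct orders at some point of $\cC_N^\circ$. These orders lie in $[0,p^l)$. Laplace expansion gives
\[\Phi=\sum_Jc_J\prod_b\phi_{J_b}^{p^{bl}},\qquad c_J\in k .\]
Evaluating the $b$-th factors at $z_b$ gives the nonzero determinant above, so some $c_J$ is nonzero. The products vanish to pairwise distinct orders. Hence $\Phi\neq0$.

Thus $\Phi$ has at most $2N^{2g+1}p^{(B-1)l}\leq2Q/N$ zeros. Since $Q\geq p^R$ exceeds any fixed power of $N$, the Weil bound gives $|\cC_N^\circ(\F_Q)|\geq Q/2$. Take for $z$ one of these points with $\Phi(z)\neq0$.
\end{proof}

\section{Simple zeros in abelian covers}

For a linear map $A$ of finite free $\Z_p$-modules, let $\rk_jA$ be the number of elementary divisors of $A$ that divide $p^j$. Equivalently, it is the largest $i$ such that multiplication by $p^j$ on $\Z_p^i$ factors through $A$.

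\begin{prop}\label{approx}
Let $M/\Q_p$ be finite, let $E_n/M$ be finite unramified, and put $d_n=[E_n:\Q_p]$. Let $h\mapsto f_h$ be linear maps from finite free $\Z_p$-modules $\Lambda_n$ to $\cO_{E_n}[[t]]$. Suppose that, for some $r$ and $j_0$, the $r$-jet maps at $0$ all have $\rk_{j_0}\geq2d_n$. Let $\varepsilon>0$. Then, along a subsequence, there are $j$, $x_n\in p\cO_{E_n}$ and $c_n\in\Lambda_n$ such that:
\begin{enumerate}
\item the map $h\mapsto f_h(x_n)$ has $\rk_j\geq(1-\varepsilon)d_n$;
\item $f_{c_n}(x_n)\to0$ and $\inf_n|f'_{c_n}(x_n)|>0$.
\end{enumerate}
\end{prop}
\begin{proof}
Take limits along a nonprincipal ultrafilter. For a sequence $A=(A_n)$ of maps with targets of rank $O(d_n)$, put
\[\rho(A)=\sup_j\lim_n\frac{\rk_jA_n}{d_n}.\]
This number does not increase under composition and is unchanged by multiplication by $p$. For a block triangular map, it is at least the sum of its values on the diagonal blocks. Since $\rk_j$ depends only on the reduction modulo $p^{j+1}$, the function $\rho$ ignores sequences tending to zero and is lower semicontinuous for uniform convergence.

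Letting $j$ grow slowly with $n$, we also find direct summands $\Lambda'_n$ of the sources, of corank $(\rho(A)+o(1))d_n$, on which $A_n$ tends to zero. For any further sequence $A'$, we have $\rho(A,A')\leq\rho(A)+\rho(A'|\Lambda')$.

Give $\prod_np\cO_{E_n}$ the supremum metric. For $x$ in this space, let $\partial_i$ be the sequence of maps taking the $i$-th Taylor coefficient of $f_h$ at $x_n$. Put $\rho_i(x)=\rho(\partial_0,\dots,\partial_i)$. These functions are bounded and lower semicontinuous, with $\rho_0\leq1$ and $\rho_r(0)\geq2$. So, given $\delta>0$, there is a nonempty open set on which $\rho_r>3/2$ and each of $\rho_0,\dots,\rho_r$ varies by at most $\delta$. Fix $x$ in it.

For $1\leq i\leq r$, let $\Lambda^{(i)}$ be summands as above for $(\partial_0,\dots,\partial_{i-1})$. Put $\theta_i=\rho(\partial_i|\Lambda^{(i)})$, so that $\theta_i\geq\rho_i-\rho_{i-1}$. For $v\in\prod\cO_{E_n}$, consider on $\Lambda\oplus\Lambda^{(i)}$ the map
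\[A_{i,v}(h,h')=(\partial_0h,\dots,\partial_{i-2}h,\ \partial_{i-1}h+iv\,\partial_ih').\]
Up to a sequence tending to zero, it is congruent modulo $p^b$ to the $(i-1)$-jet of $f_h+p^{-b}f_{h'}$ at $x+p^bv$. Letting $b\to\infty$ gives
\begin{equation}\label{semi}
\rho(A_{i,v})\leq\rho_{i-1}+\delta .
\end{equation}

For $i\geq2$ and $v=1$, the left side is at least $\rho_{i-2}+\theta_i$. Hence $\rho_{i-1}-\rho_{i-2}\geq\rho_i-\rho_{i-1}-\delta$. The sum of the increments is $\rho_r-\rho_0>1/2$. For small $\delta$ it follows that
\[\theta_1\geq\rho_1-\rho_0\geq\frac1{2r}-r\delta\geq\frac1{4r}.\]
This gives elements $c_n\in\Lambda_n^{(1)}$ satisfying (2).

To prove (1), fix $j$. The images of $\partial_0$ and $\partial_1|\Lambda^{(1)}_n$ contain $p^j(A\cap\cO_{E_n})$ and $p^j(B\cap\cO_{E_n})$ respectively, where $A,B\subset E_n$ are $\Q_p$-subspaces whose dimensions are the corresponding values of $\rk_j$. Let $e_M$ be the ramification index of $M$. For $0\leq i<e_M$, the leading terms of elements of $A$ of valuation $i$ span an $\F_p$-subspace $\gr_iA$ of the residue field, and $\sum_i\dim\gr_iA=\dim A$. Put $\mu=\lceil\min(d_n-\dim A,\dim B)/e_M\rceil$. Some $\gr_iA$ has codimension at least $\mu$, and some $\gr_{i'}B$ contains a subspace of dimension $\mu$. Lift a basis of the latter, and let $B'\subset B$ be the span of the lifts.

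If the dimensions of two subspaces of a finite field add up to at most its degree, some nonzero scalar is not a ratio of their nonzero elements. So there is $v_n$ with $|p|<|v_n|\leq1$ such that
\[|y+v_ny'|=\max(|y|,|v_ny'|)\qquad(y\in A,\ y'\in B').\]
Then $\rk_{j+1}A_{1,v}\geq\dim A+\mu$. Letting $j\to\infty$ and using (\ref{semi}) gives $\min(1-\rho_0,\theta_1)\leq e_M\delta$. For small $\delta$, this forces $\rho_0>1-\varepsilon$.
\end{proof}

\begin{prop}\label{supply}
Let $Y/L$ be a hyperbolic curve. There is a finite extension $L_0/L$ such that, for every finite $M/L_0$ and every $\varepsilon>0$, one can find:
\begin{itemize}
\item a geometrically connected, geometrically abelian \'etale cover $Y'\to Y_{L_0}$, and a space $V\subset H(Y')$ that is ordinary over $\breve L_0$;
\item a simple zero $(c,z)$ of $V$, with $z$ and its parameter defined over $\breve M$;
\item a finite unramified extension $E/M$, and a $\Q_p$-subspace $A\subset E$ of dimension at least $(1-\varepsilon)[E:\Q_p]$,
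\end{itemize}
such that $\dist(a_z,E)\leq\varepsilon|a_z|$, and $\dist(x,W_z)\leq\varepsilon|x|$ for all $x\in A$.
\end{prop}
\begin{proof}
It suffices to construct a sequence of pairs $(Y',V)$, finitely generated submodules $\Lambda_n\subset V$, and open unit disks in $Y'$ defined over $\breve M$, such that the expansions of $\omega_h$ for $h\in\Lambda_n$ are congruent modulo $p^n$ to series $f_h$ as in Proposition \ref{approx}. Indeed, Hensel's lemma then gives a simple zero of $\omega_{c_n}$ at distance $o(1)$ from $x_n$. Assertions (2) and (1) of that proposition give the two estimates.

In particular, a constant sequence will do in the following situation:
\begin{itemize}
\item[$(*)$] $Y'(E)\neq\emptyset$, and the forms $\omega_h$, $h\in V$, that are defined over $E$ form a $\Q_p$-space of dimension at least $2[E:\Q_p]$.
\end{itemize}
One takes a small disk defined over $E$ and a small lattice; the $r$-jet map is injective for large $r$. Let $g$ be the genus of $\overline Y$.

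\emph{Genus zero.} Choose $L_0$ such that $Y\subset\mathbb P^1\setminus\{0,1,\infty\}$, with coordinate $x$. Let $q$ be the order of the residue field of $M$, put $N=q^s-1$, and let $Y'$ be the cover $t^N=x$. The Kummer classes of the units $t-\zeta$, $\zeta\in\mu_N$, span an ordinary space of dimension $N$ with $V^0=0$. Their forms are defined over $E=M(\mu_N)$, which has degree $s$ over $M$. So $(*)$ holds for large $s$.

\emph{Genus one.} Take a cusp as origin, and choose $L_0$ such that $\overline Y$ has good or split multiplicative reduction. In the first case, pull $Y$ back by multiplication by $N=\ell^i$, where $\ell\neq p$. The units with divisors supported on the $N$-torsion give $N^2-1$ independent classes, defined over an unramified extension of degree $O(N)$. In the second case, use the isogeny $\mathbb G_m/q_Y^{N\Z}\to\mathbb G_m/q_Y^\Z$. Its kernel is rational and gives $N-1$ independent classes over $L_0$. In both cases $(*)$ holds for large $N$.

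\emph{Genus at least two.} Choose $L_0$ such that $\overline Y$ has a stable model $\fY$ with rational components, nodes and branches, and a point $y_0\in Y(L_0)$ with smooth reduction. For $p\nmid N$, let $\fY_N\to\fY$ be the \'etale cover with geometric group $T_N=\pi_1(\fY_k)^{\mathrm{ab}}/N$ that is split above $y_0$. Let $Y'$ be the preimage of $Y$. Call $\chi\neq1$ good if it is good on each normalized component of positive genus. Almost all characters of $T_N$ are good as $N\to\infty$. Let $V$ be the sum of the good isotypic parts of $H(\overline Y{}')$, and let $V^0$ be the good part of its subspace $H^1(\fY_{N,k},\Q_p(1))$.

After extension of scalars, each good $\chi$ contributes $2g-2$ to $\dim V$. Its contribution to $\dim V^0$ is computed from the normalization. A component of genus $g_v>0$ contributes $g_v-1$, and the dual graph contributes
\[\beta=\#\{\text{nodes}\}-\#\{\text{rational components}\}.\]
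The total is $g-1$. Inertia acts trivially on $V^0(-1)$, so $V^0$ is isotropic for the cup product, which is nondegenerate on $V$. Hence $V/V^0$ is dual to $V^0(-1)$, and $V$ is ordinary over $\breve L_0$.

Suppose that $\fY_k$ is singular. Then $\beta\geq1$ by stability, and $|T_N|\geq N^2$. Take $N=\ell^i$. Frobenius acts on the fibres above the nodes through $\ell$-adic affine transformations. So it acts trivially on the dual graph of $\fY_N$ over an unramified extension $E/M$ of degree $O(N)$. The Frobenius of $E$ then has at least $N^2/2$ independent fixed vectors in $V^0(-1)$, hence also in the dual $V/V^0$. By Proposition \ref{ord}, $(*)$ holds for large $N$.

Suppose finally that $\fY_k=\cC$ is smooth. Use the notation of Section 2, with $\F_q$ the residue field of $L_0$, and with $\cC^\circ$ avoiding the reductions of the cusps. Fix $r$ with $\gamma'r\geq2[M:\Q_p]$, and take $z$ as in Proposition \ref{jets}. Its residue disk has a parameter $t$ over the unramified extension $L_1/L_0$ with residue field $\F_Q$.

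Let $\Lambda_n$ be the $\cS$-part of $H^1(\overline Y{}'_C,\Z_p(1))$, and put $\Lambda_n^0=\Lambda_n\cap V^0$. Reduction of $p$-torsion line bundles is surjective, and logarithmic forms are identified with $\Pic(\cC_N)[p]$. This gives a surjection $\Lambda_n\to U_\cS$.

On the residue disk, $\omega_h=du/u$ with $u\in1+t\cO_C[[t]]$. Modulo $p$-th powers and constants, $u$ is a local equation of the $\mu_p$-torsor on $\fY_N$ defined by $h$. So $\omega_h$ is integral, and it reduces to the expansion of the image of $h$ in $U_\cS$. In particular $\Lambda_n^0$ maps to zero. Comparing ranks gives $(\Lambda_n/\Lambda_n^0)/p\simeq U_\cS$.

By Proposition \ref{order}, the Frobenius of $\F_Q=\F_{q^{ap^n}}$ therefore acts trivially on $\Lambda_n/\Lambda_n^0$ modulo $p^n$. So the expansion of $\omega_h$ is congruent modulo $p^n$ to a series $f_h\in\cO_{L_1}[[t]]$, which we choose linearly in $h$. Put $E_n=ML_1$. By Proposition \ref{jets}, the $r$-jet map has $\rk_0\geq\gamma'rs\geq2[E_n:\Q_p]$.
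\end{proof}

\section{Stationary phase}

Fix an odd prime $\ell\neq p$ and an embedding of $\mu_{p^\infty}$ in $\overline\F_\ell^\times$. Let $Z$ be a hyperbolic curve over $F$. Let $\Gamma\subset G_F$ be a closed subgroup acting trivially on $\Z_p(1)$, and let $\Pi_{Z,\Gamma}$ be its preimage in $\Pi_Z$. A continuous homomorphism $h:\Pi_{Z,\Gamma}\to\Z_p(1)$ defines a form $\omega_h$ over $C^\Gamma$. Its reduction modulo $p^n$ defines a rank one $\overline\F_\ell$-sheaf $\cL_n(h)$.

If $h$ is unramified at $z\in\overline Z(F)$, it has a value $h(z)\in\Hom(\Gamma,\Z_p(1))$. On a small enough disk around $z$, the sheaf $\cL_n(h)$ is then the constant character given by $h(z)$. For $z,z_0\in Z(F)$ in a common small disk, Proposition \ref{HT} gives
\begin{equation}\label{value}
h(z)-h(z_0)=\kappa\Big(\int_{z_0}^z\omega_h\Big)\quad\text{in }\Hom(\Gamma,\Q_p(1)).
\end{equation}
Indeed, the torsor $h-h(z_0)$ and the Kummer torsor of $\exp\int_{z_0}\omega_h$ agree geometrically, and both are trivial at $z_0$.

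We use comparison, excision and base change for the \'etale cohomology of analytic spaces \cite[\S\S4.3, 5.2, 5.3, 7.1]{Ber}. The proof below adapts the classical method of integrating along a vector field away from the critical points.

\begin{prop}\label{phase}
Let $c,h$ be two such homomorphisms, and let $j\geq0$. Assume that $\omega_c\neq0$ and that its zeros $z_i$ lie in $\overline Z(F)$. Let $D_i$ be sufficiently small open disks around the $z_i$. Then, for all large $n$:
\begin{enumerate}
\item with $\cL=\cL_n(c)\otimes\cL_j(h)$, there is a $\Gamma$-equivariant isomorphism
\[\bigoplus_iH^1_c((D_i\cap Z)_C,\cL)\simeq H^1_c(Z_C,\cL);\]
\item if $z_i$ is a simple zero and not a cusp, then $H^1_c(D_{i,C},\cL_n(c))$ has dimension one.
\end{enumerate}
\end{prop}
\begin{proof}
Work over $C$, and extend $\cL$ by zero to $\overline Z$. The complement $U$ of the $D_i$ in $\overline Z^{\mathrm{an}}$ is affinoid. For (1), it suffices to prove $R\Gamma(U,\cL)=0$.

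The vector field dual to $\omega_c$ is a bounded derivation of $\cO(U)$ that vanishes at the cusps. Its exponential defines a flow $\Phi:B^+\times U\to U$, where $B^+$ is a small disk with coordinate $s$. The flow fixes the cusps, and $(s,y)\mapsto(s,\Phi(s,y))$ is an automorphism. Closed disks are acyclic, so for every closed disk $B\subset B^+$ centred at $0$ we have
\[R\Gamma(B\times U,\Phi^*\cL)\simeq R\Gamma(B\times U,\mathrm{pr}_U^*\cL)\simeq R\Gamma(U,\cL).\]
By base change, it remains to choose $B$ and $n$ such that $R\Gamma(B,\Phi_y^*\cL)=0$ for every geometric point $y$ of $U$. This is clear when $y$ is a cusp.

For other $y$ we have $\Phi_y^*\omega_c=ds$, so $\Phi_y^*c$ is the Kummer class of $\exp s$. The class $\Phi_y^*h$ comes from a unit $u$ on the interior of $B^+$ with $u(0)=1$. On $B$, the function $|u-1|$ is bounded by the ratio of the radii. So if $B$ is small enough, independently of $y$, then $\Phi_y^*\cL_j(h)$ is trivial on $B$, and $\exp$ identifies $B$ with a closed disk around $1$. The preimage of that disk under $x\mapsto x^{p^n}$ is a disjoint union of closed disks. For large $n$, each of them is stable under $\mu_p$. So $\mu_p$ acts trivially on the cohomology of the preimage, and no faithful character of $\mu_{p^n}$ occurs in it. This proves (1).

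In (2), a suitable coordinate $x$ over $C$ makes $c$ the Kummer class of $1-x^2$ near $z_i$. So it suffices to treat this class on $\mathbb A^1\setminus\{\pm1\}$. Its form has the single zero $x=0$. By (1), the local term is the global $H^1_c$. This has dimension one, because the sheaf is nontrivial and the Euler characteristic is $-1$.
\end{proof}

\section{Transport of zeros}

From now on, $\alpha:\Pi^m_X\to\Pi^m_Y$ is as in Theorem \ref{main}. We first recall some standard properties of local Galois groups.

\begin{prop}\label{galois}
\begin{enumerate}
\item An open subgroup of $P_{\Q_p}$ has trivial centralizer in $G_{\Q_p}$.
\item The map $\alpha$ induces an open homomorphism $G_K\to G_L$, still denoted $\alpha$. Its kernel is pro-$p$, and $\alpha(I_K)$ is an open subgroup of $I_L$.
\end{enumerate}
\end{prop}
\begin{proof}
By class field theory, an element of the centralizer fixes an open subgroup of $1+\mathfrak m_M$ for every finite Galois extension $M/\Q_p$. So it is trivial.

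For every finite $M/\Q_p$, the group $P_M$ is a nonabelian free pro-$p$ group. An abelian closed normal subgroup of $G_M$ therefore meets it trivially, hence centralizes it, hence is trivial. The image of $\Delta^m_X$ in $G_L$ is solvable and normal in an open subgroup, so it is trivial.

For the rest, we may assume that $G_K\to G_L$ is onto. The image of $P_K$ in $G_L/P_L$ is a normal pro-$p$ subgroup. It centralizes the tame inertia, so it is trivial. We get a surjection of tame quotients. In a tame quotient, the tame inertia is the preimage of the torsion of the abelianization. So we get an open map on tame inertia $\prod_{\ell\ne p}\Z_\ell$ and a surjection on the quotients $\widehat\Z$. Both are necessarily injective, and (2) follows.
\end{proof}

Choose a prime $\ell$ larger than $p$ and than the index of the image of $\alpha$. For a connected cover $Y'\to Y_C$ with $\Delta_{Y'}\supset\Delta_Y^{[m-1]}$, let $X'\to X_C$ be the connected cover defined by the preimage of $\Delta_{Y'}$. We give these covers compatible models over finite extensions, which we enlarge when needed. Call $Y'$ \emph{admissible} if it is Galois and $\Delta_{Y'}\supset\Delta_Y^{[m-2]}$. Since $m\geq3$, abelian covers are admissible. Characters of $\Delta_{Y'}$ are trivial on $\Delta_Y^{[m-1]}$ when $Y'$ is admissible, so there is a pullback $\alpha^*:H(Y')\to H(X')$.

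\begin{prop}\label{inject}
\begin{enumerate}
\item If $\cL$ is a character of $\Delta_{Y'}/\Delta_Y^{[m-1]}$ with values in $\overline\F_\ell^\times$, then $\alpha$ induces an injection $H^1(Y',\cL)\to H^1(X',\alpha^*\cL)$.
\item If $Y'$ is admissible, then $\alpha^*:H(Y')\to H(X')$ is injective.
\item We have $\cyc\circ\alpha=\cyc$ on an open subgroup of $I_K$.
\end{enumerate}
\end{prop}
\begin{proof}
A cocycle with values in $\cL$ restricts to a homomorphism on $\Delta_Y^{[m-1]}$, so it vanishes on $\Delta_Y^{[m]}$. The quotient of $\alpha(\Pi_X^m)\cap\Delta_Y^m$ by $\alpha(\Delta_X^m)$ is pro-$p$ by Proposition \ref{galois}. So the image of $\Delta_{X'}$ in $\Delta_{Y'}/\Delta_Y^{[m]}$ has index prime to $\ell$. Restriction and inflation are then injective, which gives (1).

If a nonzero integral class were killed by $\alpha^*$, all the cyclic covers of $Y'$ that it defines would correspond to the same cover $X'$. Their first Betti numbers are unbounded, contradicting (1). This gives (2).

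By Proposition \ref{supply}, some admissible $H^1(Y',\Q_p)$ has the subquotient $\cyc^{-1}$ on an open subgroup of inertia. By (2) and Proposition \ref{HT}, either $\cyc\circ\alpha$ or $(\cyc\circ\alpha)/\cyc$ has finite image on $I_K$. The first is impossible, since $\alpha(I_K)$ is open in $I_L$.
\end{proof}

Fix $L_0$ as in Proposition \ref{supply}, and an open subgroup $I\subset I_K$ as in (3) with $\alpha(I)\subset I_{L_0}$. Thus $\alpha^*$ carries ordinary spaces to ordinary spaces.

\begin{prop}\label{transport}
Let $Y'$ be admissible. Let $V\subset H\subset H(Y')$ be subspaces stable under an open subgroup of inertia, with $V$ ordinary. Let $(c_0,z_0)$ be a simple zero of $V$, and let $z(c)$ be its continuation, with differential $\delta$. Every neighbourhood of $c_0$ contains a nonempty open set $\mathcal V\subset V$ with the following property. For every small enough open subgroup $G\subset I$, with $\Gamma$ the kernel of its action on $H\oplus\Q_p(1)$, one of the following holds.
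\begin{enumerate}
\item[(a)] There is an analytic map $z':\mathcal V\to X'(C^G)$, with differential $\delta'$, such that at every $c\in\mathcal V$ and for all $c'\in V$, $h\in H$,
\[\kappa\big(\langle\omega_h,\delta(c')\rangle\big)\circ\alpha=\kappa\big(\langle\omega_{\alpha^*h},\delta'(c')\rangle\big)\quad\text{in }\Hom(\Gamma,\Q_p(1)).\]
\item[(b)] The left side of this formula vanishes for all $c\in\mathcal V$ and $c',h\in V$.
\end{enumerate}
\end{prop}
\begin{proof}
By Propositions \ref{ord} and \ref{inject}, the forms $\omega_{\alpha^*c}$ are defined over a fixed field $F$, and are nonzero for $c$ near $c_0$. By Bertini's theorem, for $c$ in a dense open subset of $V$, each zero of $\omega_{\alpha^*c}$ is either a base point of the linear system or a simple zero outside the cusps.

We may therefore choose $\mathcal V$ and $G$ such that these zeros are given by analytic maps $z_i':\mathcal V\to\overline X{}'(C^G)$. Each $z_i'$ is either a constant base point or takes values in a small disk of $X'$. In the same way, we arrange that $z_0$ and all the zeros of $\omega_c$ are rational over $C^{\alpha(G)}$. After scaling, $\mathcal V$ lies in the lattice $\Psi$ of integral classes of $H$. Extend each $h\in\Psi$ to $\Pi_{Y',\alpha(\Gamma)}$ by requiring $h(z_0)=0$, and put $\alpha^*h=h\circ\alpha$.

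Fix $c\in\mathcal V$, and write $z=z(c)$, $z_i'=z_i'(c)$. Let $\Psi_i\subset\Psi$ consist of the $h$ such that $\alpha^*h$ is unramified at $z_i'$. Define
\[\epsilon_i:\Psi_i\to\Hom(\Gamma,\Z_p(1)),\qquad\epsilon_i(h)=h(z)\circ\alpha-(\alpha^*h)(z_i').\]
We claim that some $\epsilon_i$ is zero.

Suppose not. Let $b$ be twice the genus of $X'$ plus its number of cusps. This bounds both the number of zeros and the dimension of $H^1_c$ of any rank one sheaf. Choose $j$ such that each $\epsilon_i$ takes more than $b^2$ values modulo $p^j$. Apply Proposition \ref{phase} on both curves, simultaneously for all $h\in\Psi/p^j\Psi$. The disks can be taken so small that the sheaves attached to these $h$ are constant on them whenever they are unramified.

Let $\theta$ be the character of $\Gamma$ on the local term of $\cL_n(c)$ at $z$. Then $\theta\cdot h(z)$ is a constituent of $H^1_c(Y',\cL_n(c)\otimes\cL_j(h))$. By duality and Proposition \ref{inject}, it is also a constituent of the corresponding group on $X'$. So it is a constituent of the local term $M_i(h)$ at some $z_i'$.

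For $h_1\in\Psi_i$ we have $M_i(h+h_1)=M_i(h)\otimes(\alpha^*h_1)(z_i')$. So $\theta\cdot(h+h_1)(z)$ occurs in $M_i(h+h_1)$ exactly when $\theta\cdot h(z)\cdot\epsilon_i(h_1)$ occurs in $M_i(h)$. This happens for at most $b$ values of $\epsilon_i(h_1)$ modulo $p^j$. Each index $i$ thus accounts for a proportion less than $1/b$ of $\Psi/p^j\Psi$. As there are at most $b$ indices, we have a contradiction, and the claim follows.

By (\ref{value}), the sets $\{c:\epsilon_i=0\}$ are closed. They cover $\mathcal V$, so one of them has nonempty interior, and we shrink $\mathcal V$ to it. If $z'_i$ is not a cusp, differentiating the identity $\epsilon_i=0$ by means of (\ref{value}) gives (a). If it is a cusp, it is a base point. Then all classes of $\alpha^*V$ are unramified there, and differentiating gives (b).
\end{proof}

\section{Reconstruction of the field and of the curve}

For $x\in C_0$, regard $\kappa(x)$ as a class on a small open subgroup of inertia, and put
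\[\phi(x)=\log(\alpha^*\kappa(x))\in C_0 .\]
The map $\phi$ is $\Q_p$-linear and is bounded on each $F$. Its kernel has dimension at most one, because $\alpha^*$ is injective on these classes. It satisfies $\sigma\phi(x)=\phi(\alpha(\sigma)x)$ for $\sigma\in I$.

\begin{prop}\label{ranktwo}
Let $Y'$, $V$ and $(c,z)$ be as in Proposition \ref{supply}, and let $\sigma\in I$. Then all $3\times3$ minors of the bilinear form $(x,y)\mapsto(\sigma-1)\phi(xy/a_z)$ on $W_z$ vanish.
\end{prop}
\begin{proof}
The assertion is a closed condition on $c$, since $\phi$ is continuous on $\breve M$. So we may assume $c\in\mathcal V$, where $\mathcal V$ comes from Proposition \ref{transport} with $H=V$.

Let $x=f_h(0)$ and $y=f_{c'}(0)$. By that proposition, $\alpha^*\kappa(xy/a_z)$ and $\kappa(x'y')$ agree on $\Gamma$, where $x'\in C_0$ depends only on $h$ and $y'\in C_0$ only on $c'$. In case (b), take $x'=0$. By Proposition \ref{inv}, the difference of these classes is fixed by $I$. Taking logarithms gives
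\[(\sigma-1)\phi(xy/a_z)=\sigma(x')\sigma(y')-x'y',\]
which has rank at most two.
\end{proof}

\begin{prop}\label{field}
There is $\tau\in G_{\Q_p}$ such that $\alpha(\sigma)=\tau^{-1}\sigma\tau$ for all $\sigma\in G_K$.
\end{prop}
\begin{proof}
Let $M/L_0$ be a finite Galois extension such that the image $\Sigma$ of $\alpha(I)$ in $\Gal(M/L_0)$ has order at least $3$. Put $d=[M:\Q_p]$. Write $\phi|_M=\sum_\tau b(\tau)\tau$, where $\tau$ runs over the embeddings $M\to\overline\Q_p$. Let $\sigma\in I$ have image $\bar\sigma\in\Sigma$. We first show that
\begin{equation}\label{two}
b(\tau\bar\sigma^{-1})\neq b(\tau)\quad\text{for at most two embeddings }\tau .
\end{equation}

Decompose $B=(\sigma-1)\phi$ on $\breve M$ as $\sum_\tau B_\tau$, where the $B_\tau$ are bounded and $B_\tau(ux)=\tau(u)B_\tau(x)$ for $u\in M$. Then $B_\tau(1)=b(\tau\bar\sigma^{-1})-b(\tau)$. Suppose that $|B_\tau(1)|\geq\eta>0$ for three embeddings $\tau$.

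Apply Proposition \ref{supply} with $\varepsilon<1/(2d)$. Scale $c$ so that $|p|<|a_z|\leq1$, and choose $a\in E$ with $|a-a_z|\leq\varepsilon|a_z|$. The $M$-subspace $A'=\{x\in E:Mx\subset A\}$ has more than half the dimension of $E$. Put $A^\circ=A'\cap\cO_E$. The products of two elements of $A^\circ$ generate the group $\cO_E$. Indeed, this holds in the residue field because the trace pairing is nondegenerate, and Nakayama's lemma applies since $E/M$ is unramified.

In particular $a$ is a sum of such products. So each of the three forms $B_\tau(xy/a)$ takes a value of size at least $\eta$ at some pair $(x_i,y_i)$ of elements of $A^\circ$, $i=0,1,2$. Substitute $x=\sum\lambda^ix_i$ and $y=\sum\mu^iy_i$. The product of the three forms becomes a polynomial in $(\lambda,\mu)$ of bidegree at most $(6,6)$ and Gauss norm at least $\eta^3$. Hence it has size at least $C_p\eta^3$ at some point of $\Z_p^2$, where $C_p>0$ depends only on $p$.

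For the resulting $x,y\in A^\circ$ and a basis $(u_i)$ of $\cO_M$, we have
\[B(u_ix\cdot u_jy/a)=\sum_\tau\tau(u_i)\tau(u_j)B_\tau(xy/a).\]
The matrix $(\tau(u_i))$ is fixed and invertible. So the matrix on the left has a $3\times3$ minor bounded below independently of $\varepsilon$. But its entries are bounded, and by Proposition \ref{ranktwo} it lies within $O(\varepsilon)$ of a matrix of rank at most two. This is a contradiction for small $\varepsilon$, and (\ref{two}) is proved.

The group $\Sigma$ acts freely on the embeddings. By (\ref{two}), there are at most $2(|\Sigma|-1)$ ordered pairs of embeddings that lie in a common orbit and have different values of $b$. An orbit on which $b$ is not constant contains at least that many such pairs, with equality only if $b$ is constant off one point. The function $b$ is not $\Sigma$-invariant: otherwise $\phi$ would kill $\sum_{\bar\sigma}(\bar\sigma-1)M$, which has dimension at least two. Therefore
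\[\phi|_M=\beta\tau_M+\phi_0,\qquad\beta\neq0,\quad\phi_0\bar\sigma=\phi_0\ \text{ for all }\bar\sigma\in\Sigma.\]
As $|\Sigma|\geq3$, the embedding $\tau_M$ in such an expression is unique. The relation $\sigma\phi=\phi\alpha(\sigma)$ now gives $\sigma\tau_M=\tau_M\alpha(\sigma)$ for all $\sigma\in I$.

Letting $M$ grow, compactness gives $\tau\in G_{\Q_p}$ with $\alpha(\sigma)=\tau^{-1}\sigma\tau$ on $I$. For any $\sigma\in G_K$, the element $\alpha(\sigma)^{-1}\tau^{-1}\sigma\tau$ centralizes $\tau^{-1}(I\cap\sigma^{-1}I\sigma)\tau$. It is trivial by Proposition \ref{galois}.
\end{proof}

Conjugating $Y$ by $\tau$, we now assume that $L\subset K$ and that $\alpha$ lies over the inclusion $G_K\subset G_L$.

\begin{prop}\label{curve}
Let $Y_0$ be an admissible cover on which $\Omega^1(\log)$ is very ample, and let $X_0$ be the corresponding cover of $X_C$. There is a unique morphism $f_0:X_0\to Y_0$ such that $f_0^*\omega_h=\omega_{\alpha^*h}$ for all $h\in H(Y_0)$. It is dominant.
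\end{prop}
\begin{proof}
Put $H_0=H(Y_0)$. For tangent vectors $v$ of $Y_0$ and $v'$ of $X_0$, define elements of $\Hom_{\Q_p}(H_0,C)$ by
\[\lambda_Y(v)(h)=\langle\omega_h,v\rangle,\qquad\lambda_X(v')(h)=\langle\omega_{\alpha^*h},v'\rangle .\]
By Proposition \ref{HT}, $\lambda_Y$ defines the log-canonical embedding of $\overline Y_0$, followed by a linear embedding. Since $\alpha^*$ is injective and $\lambda_X$ will be shown to be nonzero, any $f_0$ as in the statement is nonconstant and is determined by $\lambda_X$. So it remains to construct $f_0$.

Choose $F\supset\breve L_0\breve K$ over which $Y_0$ and $X_0$ are defined, such that the image of $G_F$ on $H_0\oplus\Q_p(1)$ has connected Zariski closure. Let $\cK\subset\Hom(H_0,C)$ be the $F$-span of $\Hom_{G_F}(H_0,C)$ and of the images of $\Hom_G(H_0,\mathbb U)$, for $G$ open in $G_F$. The first space has $F$-dimension at most $\dim H_0$. The second spaces form a directed union, and have $\Q_p$-dimension at most $\dim H_0$, by the usual bound on $D_{\mathrm{cris}}$. Hence $\dim_F\cK\leq2\dim H_0$.

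Apply Proposition \ref{supply} with $\varepsilon<1/2$. The valuations of the elements of $A$, and hence of $W_z$, meet at least half of the classes of $|\breve M^\times|/|\breve L_0^\times|$. So if $M$ is sufficiently ramified, $W_z$ spans an $F$-space of dimension greater than $2\dim H_0$. This remains true for nearby $c$. Pull $V$ and its simple zero back to a component of the fibre product of the abelian cover with $Y_0$. This component is admissible, and we apply Proposition \ref{transport} to it with $H=V+H_0$.

In case (b), Proposition \ref{inv} would give $xy/a_z\in F$ for all $x,y\in W_z$, contradicting the dimension of its span. So (a) holds. Push $z(c)$, $z'(c)$ and their differentials down to $Y_0$ and $X_0$, and put
\[\lambda=\lambda_Y(\delta(c'))-\lambda_X(\delta'(c'))\in\Hom_G(H_0,C).\]
By (a), the boundary of $\lambda$ in $H^1(G,\Hom(H_0,\Q_p(1)))$ for the sequence (\ref{fund}) vanishes on $\Gamma$. We may take $G$ normal in $G_F$, and this boundary is then fixed by $G_F$, by Proposition \ref{inv}. So $\lambda$ minus its average over $G_F/G$ has zero boundary, and lifts to $\mathbb U$. Thus $\lambda\in\cK$.

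The vectors $\delta(c')$ span an $F$-space of dimension greater than $\dim_F\cK$. Working modulo the image under $\lambda_X$ of the tangent line at $z'(c)$, we deduce that the $C$-line defined by $\lambda_Y$ at $z(c)$ equals that image. In particular $\lambda_X\neq0$. As $z(c)$ takes infinitely many values, $\lambda_X$ defines a dominant morphism $f_0:\overline X_0\to\overline Y_0$, and $f_0(z'(c))=z(c)$ on $\mathcal V$.

Differentiating gives $df_0\circ\delta'=\delta$. So the $C$-linear map $\lambda_Y\circ df_0-\lambda_X$ on the tangent line at $z'(c)$ sends $\delta'(V)$ into $\cK$. The $F$-span of $\delta'(V)$ is too large for this map to be injective, so the map is zero. Hence $f_0^*\omega_h=\omega_{\alpha^*h}$ at infinitely many points, and therefore everywhere. Each cusp of $Y_0$ is a pole of some $\omega_h$, so its preimages are cusps of $X_0$. Thus $f_0(X_0)\subset Y_0$.
\end{proof}

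\begin{proof}[Proof of Theorem \ref{main}]
The inclusion $\alpha(\Delta^m_X)\subset\Delta^m_Y$ is Proposition \ref{galois}. The sheaf $\Omega^1(\log)$ is very ample on every cover with at least three cusps. If $Y$ is proper, it is very ample on every Galois cover of degree divisible by $3$, because an automorphism of order $3$ of a hyperelliptic curve has a fixed point. So Proposition \ref{curve} applies to a cofinal family of admissible covers $Y_0$, which we may take to be defined by normal subgroups of $\Pi_Y$.

By uniqueness, the maps $f_0$ commute with the transition maps, and are equivariant with respect to $\alpha$ for the semilinear actions of $\Pi_X^{m-2}$ and $\Pi_Y^{m-2}$. In particular they are defined over $\overline\Q_p$. In the limit they give an $\alpha$-equivariant morphism from the $\Pi_X^{m-2}$-cover of $X$ to the $\Pi_Y^{m-2}$-cover of $Y$. Its quotient is the required $f$.

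For uniqueness, let $f$ and $f'$ induce the same map $\Pi^1_X\to\Pi^1_Y$. A morphism of schemes $X\to Y$ lies over an embedding $L\to K$, which is automatically continuous. By Proposition \ref{galois}(1), the embeddings attached to $f$ and $f'$ agree. For $K'/K$ finite and $x\in X(K')$, the points $f(x)$ and $f'(x)$ define $\Delta_Y^1$-conjugate sections. So the Kummer class of $f(x)-f'(x)$ in the generalized Jacobian $J$ of $Y$ is trivial. Since $\bigcap_nnJ(K')=0$ and $Y_{K'}$ embeds in $J$, we get $f(x)=f'(x)$. Hence $f=f'$.

If $\alpha$ is an isomorphism, uniqueness shows that the morphism attached to $\alpha^{-1}$ is inverse to $f$.
\end{proof}

\section{The metabelian quotient}

Let $\Delta$ be the metabelian geometric fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$. It is the free metabelian profinite group on two generators $x,y$. Over a finite extension $K$ of $\Q_p$, a tangential base point identifies $\Pi^2$ with $\Delta\rtimes G_K$. In this action, $G_{K(\mu_\infty)}$ fixes $x$ and acts trivially on $\Delta^{\mathrm{ab}}$. The following observation goes back to Ihara \cite{Ih}.

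\begin{prop}\label{abelian}
The group $G_{K(\mu_\infty)}$ acts on $\Delta$ through an abelian quotient.
\end{prop}
\begin{proof}
The commutator subgroup of $\Delta$ is generated by $\gamma=xyx^{-1}y^{-1}$ as a module over the commutative ring $\widehat\Z[[\Delta^{\mathrm{ab}}]]$. Write $\sigma(y)=(\mu_\sigma\gamma)y$. Then $\sigma(\gamma)=(1+(x-1)\mu_\sigma)\gamma$. So we may take
\[\mu_{\sigma\sigma'}=\mu_\sigma+\mu_{\sigma'}+(x-1)\mu_\sigma\mu_{\sigma'},\]
which is symmetric in $\sigma$ and $\sigma'$.
\end{proof}

We combine this with a Dehn twist of a local Galois group; for such automorphisms see \cite[Ch. VII, \S5]{NSW} and \cite{Gro}.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $[M:\Q_p]=6$. By the theorem of Jannsen and Wingberg \cite[Thm 7.5.14]{NSW}, the group $G_M$ has generators $\sigma,\tau,x_0,\dots,x_6$, subject to three conditions. The closed normal subgroup generated by the $x_i$ is pro-$p$. We have $\sigma\tau\sigma^{-1}=\tau^q$, where $q$ is the order of the residue field. Finally there is one relation
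\[r(\sigma,\tau,x_0,x_1,x_2)\,[x_3,x_4][x_5,x_6]=1,\]
where $r$ is a profinite word.

So every automorphism of the free group on $x_3,x_4$ that fixes $w=[x_3,x_4]$ extends to $G_M$, fixing the other generators. There are such automorphisms multiplying either of $x_3,x_4$ by the other. Automorphisms of $G_M$ preserve the cyclotomic character \cite[Prop. 1.2.1]{HypCurve}. Hence $x_3,x_4\in G_{M(\mu_\infty)}$, and $w$ acts trivially on $\Delta$ by Proposition \ref{abelian}.

Let $\beta$ be the automorphism of $G_M$ that conjugates $x_3$ and $x_4$ by $w$ and fixes the other generators. It does not change the action of $G_M$ on $\Delta$. Therefore
\[\Delta\rtimes H\simeq\Delta\rtimes\beta^j(H)\]
for every open subgroup $H\subset G_M$ and every $j$.

Map $G_M$ to the free pro-$p$ group on $u,v$ by sending $x_3,x_6$ to $u$, sending $x_4,x_5$ to $v$, and killing the other generators. The element $x_3x_6^{-1}$ lies in the kernel. For $j\geq1$, its image under $\beta^j$ maps to $[u,v]^ju[u,v]^{-j}u^{-1}\neq1$. Passing to a finite quotient, we find an open normal subgroup $H\subset G_M$ with $\beta^j(H)\neq H$ for $1\leq j\leq6$.

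The subgroups $H,\beta(H),\dots,\beta^6(H)$ then define seven distinct Galois extensions of $M$. A Galois extension of $M$ has at most six conjugates over $\Q_p$, and isomorphisms of $p$-adic fields are $\Q_p$-linear. So two of these seven fields are not isomorphic, and we take them for $K$ and $L$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ber} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
\bibitem{CM} R. Coleman and W. McCallum, \emph{Stable reduction of Fermat curves and Jacobi sum Hecke characters}, J. reine angew. Math. 385 (1988).
\bibitem{Fon} J.-M. Fontaine, \emph{Le corps des p\'eriodes $p$-adiques}, Ast\'erisque 223 (1994).
\bibitem{Gro} N. Gropper, \emph{Surfaces and $p$-adic fields I: Dehn twists}, arXiv:2303.04309.
\bibitem{Ih} Y. Ihara, \emph{Profinite braid groups, Galois representations and complex multiplications}, Ann. of Math. 123 (1986).
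\bibitem{Laz} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).
\bibitem{RNSMumf} E. Lepage, \emph{Resolution of nonsingularities for Mumford curves}, Publ. RIMS 49 (2013).
\bibitem{Lep} E. Lepage, \emph{Resolution of non-singularities and the absolute anabelian conjecture}, arXiv:2306.07058.
\bibitem{LocProP} S. Mochizuki, \emph{The local pro-$p$ anabelian geometry of curves}, Invent. Math. 138 (1999).
\bibitem{HypCurve} S. Mochizuki, \emph{The absolute anabelian geometry of hyperbolic curves}, in Galois Theory and Modular Forms, Kluwer, 2004.
\bibitem{AAG2} S. Mochizuki, \emph{Topics in absolute anabelian geometry II}, J. Math. Sci. Univ. Tokyo 20 (2013).
\bibitem{MT} S. Mochizuki and S. Tsujimura, \emph{Resolution of nonsingularities, point-theoreticity, and metric-admissibility for $p$-adic hyperbolic curves}, RIMS preprint, version of March 2024.
\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
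\bibitem{Ray} M. Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France 110 (1982).
\bibitem{Sch} P. Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012.
\bibitem{Tate} J. Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967.
\bibitem{Yam} N. Yamaguchi, \emph{Metabelian geometry of hyperbolic curves I}, arXiv:2612.06709.
\end{thebibliography}

\end{document}
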